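\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\begin{document}

\title[Separably rationally simply connected hypersurfaces]
{Low degree hypersurfaces are separably rationally simply connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

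\begin{abstract}
In every characteristic, the rational curves of degree $e\geq 2$ through
two general points of a general hypersurface of degree $d\geq 3$ in
$\PP^n$ form a separably rationally connected variety when
$n\geq d^2-1$. For large $e$ the same holds on every smooth hypersurface
if $n\geq d^2$ and the characteristic is $0$ or larger than $d$, and in
all characteristics if $n>3d^2$. This extends a theorem of Starr.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A variety $M$ is \emph{separably rationally connected} if there are a
variety $T$ and a rational map $T\times\PP^1\dashrightarrow M$ for which
$T\times\PP^1\times\PP^1\dashrightarrow M\times M$ is dominant and
separable, cf.~\cite[IV.3]{K}. This is a birational property, and it holds
as soon as the smooth locus of $M$ contains a very free rational curve. In
Mazur's analogy between rational curves and paths, a variety is
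\emph{rationally simply connected} when the rational curves of large
degree joining two general points form a rationally connected variety.
Starr \cite[Thm.~1.1]{S} proved this for a general hypersurface of degree
$d$ in $\PP^n$, assuming that $n\geq d^2$ and that the characteristic is
$0$. Our first theorem removes the assumption on the characteristic. It
also lowers the bound by one.

\begin{thm}\label{thm-general}
Let $K$ be an algebraically closed field of any characteristic. Let
$X\subset\PP^n_K$ be a general hypersurface of degree $d\geq3$, where
$n\geq d^2-1$. Then for all $e\geq2$ the morphism
$\ev:\Mbar_{0,2}(X,e)\to X\times X$ is surjective, and its general fiber
is irreducible, normal and separably rationally connected.
\end{thm}

The open set of hypersurfaces does not depend on $e$. The second theorem
removes the assumption that $X$ is general. Denote by
$\mc{M}_{0,2}(X,e)$ the open substack of maps with irreducible domain.

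\begin{thm}\label{thm-smooth}
Let $K$ be an algebraically closed field of characteristic $p\geq0$, and
let $X\subset\PP^n_K$ be any smooth hypersurface of degree $d\geq3$. Assume
one of the following.
\begin{enumerate}
\item[(i)] $n\geq d^2$, and $p=0$ or $p>d$.
\item[(ii)] $n>3d^2$.
\end{enumerate}
Then for all sufficiently large $e$ the morphism
$\ev:\mc{M}_{0,2}(X,e)\to X\times X$ is dominant, and its general fiber is
irreducible, reduced and separably rationally connected.
\end{thm}

Theorem~\ref{thm-smooth} becomes false if one allows all $e\geq 2$, or if
one adds the whole boundary; see Section~\ref{sec-misc}. One would like to
have the bound $n\geq d^2$ for every smooth hypersurface also when
$0<p\leq d$. That is not proved here.

In characteristic $0$ the subject begins with Harris and Starr \cite{HS}.
After \cite{S}, de Jong and Starr \cite{dJS} treated a distinguished
component of the space of curves on every smooth complete intersection of
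dimension at least $3$ with $\sum d_i^2\leq n+1$. DeLand \cite{D}
constructed very twisting surfaces when $\sum d_i^2\leq n$ and the Fano
scheme of lines is smooth. So the new content of both theorems is in
positive characteristic. There the known results concern $X$ rather than
its spaces of curves. A general Fano complete intersection is separably
rationally connected \cite{Z}, \cite{CZ}. So is every smooth one of index
at least $2$ when $p$ exceeds the degrees \cite{STZ}. Starr and Xu
\cite{SX} apply rational simple connectedness in characteristic $p$, but
they impose it on a lift to characteristic $0$.

The difficulty is the failure of generic smoothness. If $p\leq d$, a smooth
hypersurface need not contain a free line. If $p>d$ it contains one, but
freeness of all lines through a general point is recorded in \cite{STZ}
only for $p>d!\,(d!-1)^{n-d-1}$.

\section{Sketch of the proof}\label{sec-sketch}

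Theorem~\ref{thm-general} is proved in Section~\ref{sec-general} by
induction on $e$. For $e=2$ the fiber is a general Fano complete
intersection. In the induction step, three rational curves in the boundary
are joined into a tree and then smoothed. The only surface needed is the
twisting quadric of \cite{HS} and \cite{S}. Very twisting surfaces, which
require $n\geq d^2$, are not used.

Theorem~\ref{thm-smooth} follows from the existence of maps
$\PP^1\times\PP^1\to X$ whose deformations move two members of a pencil of
$(1,1)$-curves independently. We call these maps $(2,2)$-free.

In case (ii) they are produced in Section~\ref{sec-dim} by counting points
over finite fields. The same count gives irreducibility in both cases. The
strategy is that of Browning and Vishe \cite{BV}, which was applied to
higher dimensional sources in \cite{BY} and \cite{M}. Instead of Weyl
differencing we use the Hooley--Katz estimate and a weight degeneration.
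Compare Hase-Liu's version of Birch's theorem with quadratically many
variables \cite{HL}, whose application to the irreducibility of spaces of
maps is announced in \cite{M}. No priority is claimed for irreducibility.

In case (i) we find a cone over a conic in $X$ that is twisting. As in
\cite{STZ}, separability comes from a zero-cycle of degree prime to $p$.
Moving the vertex of the cone shows that twisting quadrics satisfy a
spanning condition like the one in \cite[\S5]{S}. This gives very twisting
surfaces (Section~\ref{sec-cone}). In Section~\ref{sec-22} we minimize the
remaining obstruction group, in the spirit of the maximal positive
subbundles of Shen \cite{Sh} and DeLand \cite{D}. A class surviving in the
minimal group would give an invariant section of a bundle whose sections
all have positive weight. So the group is zero.

\section{Free curves and twisting surfaces}\label{sec-twist}

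\begin{hyp}
The field $K$ is algebraically closed of characteristic $p\geq0$. Fix
$d\geq3$ and $N=n+1\geq d^2$. Put $V=K^N$, and let $X\subset\PP V$ be a
smooth hypersurface with equation $F$ of degree $d$.
\end{hyp}

\begin{notat}\label{notat-basic}
Denote by $\hX\subset V$ the cone over $X$, and by $G:V\to V^\vee$ the
gradient of $F$. The kernel $E$ of $G:V\otimes\OO_X(1)\to\OO_X(d)$ is an
extension of $T_X$ by $\OO_X$. Its pullbacks are also written $E$. For
$Y\subset X$, denote by $\Gamma(Y)\subset V^\vee$ the span of the $G(y)$,
$y\in Y$. A line $\ell\subset X$ has $\dim\Gamma(\ell)\leq d$, with
equality iff it is free.

For $x\in X$, denote by $C_x\subset V$ the scheme of vectors $v$ with
$F(x+tv)=0$ identically in $t$. The gradients at $v$ of its $d$ equations
span $\Gamma(xv)$, where $xv$ is the line through $x$ and $v$. If
$x=[1:0:\dots:0]$ and $F=\sum_j x_0^{d-j}F_j(x_1,\dots,x_n)$, then $C_x$
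is defined by $F_1,\dots,F_d$.

Denote by $R_e$ the space of binary forms of degree $e$, written as
polynomials in $t$. Put $R_{e,b}=R_e\otimes R_b$, with variables $t,s$.
Denote by $Z_e\subset V\otimes R_e$ and $Z_{e,b}\subset V\otimes R_{e,b}$
the schemes of solutions of $F=0$. A solution without base points is a
morphism to $X$. For $x\in\hX$, denote by $Z_e(x)\subset Z_e$ the subscheme
where $f(0)=x$.
\end{notat}

\begin{defn}
Let $e,b\geq1$ and $0\leq a,a'\leq2$. A point $f\in Z_e$ is
\emph{$a$-free} if
$$
\partial_f^a:V\otimes R_{e-a}\to R_{de-a},\qquad
\dot f\mapsto G(f)\cdot\dot f,
$$
is surjective. A point $g\in Z_{e,b}$ is \emph{$(a,a')$-free} if the
analogous map $V\otimes R_{e-a,b-a'}\to R_{de-a,db-a'}$ is surjective. It is
\emph{twisting} if it is $(1,1)$-free.
\end{defn}

\begin{rmk}\label{rmk-basic}
(i) These conditions say that there are no base points and that
$H^1(E(-a))$, resp.\ $H^1(E(-a,-a'))$, vanishes. They persist when $a$ or
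$a'$ is lowered, and they imply that the point is a smooth point of $Z_e$,
resp.\ $Z_{e,b}$. A curve is $1$-free iff it is free, and a $2$-free curve
is very free. If $g$ is $(a,a')$-free, then $g(t,0)$ is $a$-free. For
$b=1$, the $(1,1)$-free and $(2,1)$-free surfaces play the role of the
twisting and very twisting families of lines of \cite{S}.

(ii) A \emph{cover} of $g$ is its composition with a product of finite maps
$\PP^1\to\PP^1$. If $\phi$ has degree $k$, then
$\phi_*\OO(-1)=\OO(-1)^k$ and $\phi_*\OO(-2)=\OO(-2)\oplus\OO(-1)^{k-1}$.
So for $a,a'\in\{1,2\}$, covers of $(a,a')$-free surfaces are
$(a,a')$-free.

(iii) A \emph{comb} is the special fiber of the blowing up of
$\PP^1\times\mathbb{A}^1$ at finitely many points of $\PP^1\times\{0\}$. It
comes with this smoothing. Let $g:B\times C\to X$ be a map from a product
of combs with $H^1(E)=0$. Then $g^*\OO(1)$ extends to the smoothing, and
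its positive powers have no higher cohomology. By the Jacobian criterion,
the scheme of solutions of $F=0$ is smooth over $\mathbb{A}^1$ at $g$. In
particular $g$ deforms to a map from $\PP^1\times\PP^1$.

(iv) If $B=B_1\cup B_2$ has two components and $q\in B_1$ is a smooth point
of $B$, there are exact sequences
\begin{gather*}
0\to\OO_{B_1}(-2)\to\omega_B\to\OO_{B_2}(-1)\to0,\\
0\to\OO_{B_2}(-1)\to\OO_B(-iq)\to\OO_{B_1}(-i)\to0 .
\end{gather*}
Cohomology on $B\times C$ is computed from these. For instance, (iii)
applies to a map that is twisting on each component.
\end{rmk}

A complete intersection cone that is smooth in codimension $1$ is normal
and connected, hence integral. This will be used several times.

\begin{lem}\label{lem-tree}
Let $M$ be a smooth quasi-projective variety, and let $T\to M$ be a map
from a nodal curve of genus $0$. Assume that every component $R$ of $T$
satisfies one of the following.
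\begin{enumerate}
\item[(i)] $R$ is free in $M$.
\item[(ii)] $R$ is free in a smooth divisor $\Delta\subset M$, and at
least $-\Delta\cdot R$ of the nodes on $R$ have their other branch
transverse to $\Delta$.
\end{enumerate}
If $H^0(T,\Omega_M)=0$, then $M$ contains a very free curve.
\end{lem}

\begin{proof}
Lift the map to an embedding $T\subset M\times\PP^3$. The restriction to
$R$ of the normal bundle of $T$ consists of normal fields along $R$ with
simple poles at the nodes in the direction of the other branch
\cite[Lem.~2.6]{GHS}. In case (ii) it has a subsheaf of full rank that is
an extension of a line bundle of nonnegative degree by the normal bundle of
$R$ in $\Delta\times\PP^3$. So it is globally generated in both cases.
Hence the normal bundle of $T$ is globally generated and has no $H^1$, and
$T$ can be smoothed. By semicontinuity, $\Omega_M$ has no sections on a
general smoothing.
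\end{proof}

\section{The general hypersurface}\label{sec-general}

In this section $X$ is general. For $x,y\in X$, denote by $M_e(x,y)$ the
fiber of $\ev:\Mbar_{0,2}(X,e)\to X\times X$. In any characteristic the
Kontsevich stack is a proper Artin stack with finite stabilizers and
projective coarse space \cite{AO}.

The description of $M_2(x,y)$ as a complete intersection is known in
characteristic $0$, cf.~\cite{dJS}, \cite{P}. We need to know that it is a
general one.

\begin{lem}\label{lem-conics}
For general $x,y\in X$, the fiber $M_2(x,y)$ is smooth, irreducible and
separably rationally connected. Its boundary $Y_{x,y}=\PP(C_x\cap C_y)$ is
smooth and irreducible of dimension $N-2d$.
\end{lem}

\begin{proof}
Take for $x,y$ the first two basis vectors, and let
$F=\sum x_0^kx_1^lF_{kl}(x')$ be general among the forms vanishing at them.
Here $x'=(x_2,\dots,x_n)$. The line $xy$ is not in $X$. So every point of
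$M_2(x,y)$ is a reduced plane conic
$$
\{u_0x+u_1v+u_2y\ :\ u_0u_2=\tau u_1^2\},
$$
where $v=(v_0,v_1,v')\in V$, and $(v,\tau)$ is unique up to
$(\lambda v,\lambda^2\tau)$. Reduce $F(u_0x+u_1v+u_2y)$ modulo
$u_0u_2-\tau u_1^2$. Denote by $\Phi_i$ and $\Phi_i'$ the coefficients of
$u_0^{d-i}u_1^i$ and $u_2^{d-i}u_1^i$. The fiber is the zero scheme of
$\Phi_1,\dots,\Phi_d,\Phi'_1,\dots,\Phi'_{d-1}$. Indeed, a solution
$(v,\tau)\neq0$ with $v$ in the span of $x,y$ would force $xy\subset X$.

Up to terms involving only those $F_{kl}$ of degree less than $i$, we have
$\Phi_i=F_{d-i,0}(v')$ and $\Phi'_i=F_{0,d-i}(v')$. The variables
$v_0,v_1,\tau$ occur in $\Phi'_1,\Phi_1,\Phi_2$ respectively, with the
nonzero constant coefficients $F_{1,d-1},F_{d-1,1},F_{d-1,1}$. Eliminate
them. Then $\tau$ becomes a general quadric in $v'$, and the remaining
equations become independent general forms in $v'$. Their degrees add up to
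$d^2-4\leq N-3$. So $M_2(x,y)$ is a general Fano complete intersection in
$\PP^{N-3}$, and $Y_{x,y}=\{\tau=0\}$ is a general quadric section. By
\cite{CZ}, a general Fano complete intersection is separably rationally
connected in every characteristic.
\end{proof}

Call lines $\ell_1,\dots,\ell_k\subset X$ through a common point
\emph{independent} if $\sum\Gamma(\ell_i)$ has the largest possible
dimension, $k(d-1)+1$.

\begin{lem}\label{lem-lines}
\begin{enumerate}
\item[(i)] For every $x\in X$, the cone $C_x$ has dimension $N-d$.
\item[(ii)] Non-free lines have codimension at least $2$ among all lines.
Dependent pairs have codimension at least $2$ among all pairs of lines
through a common point.
\item[(iii)] For general $z,y\in X$, general $u,u'\in Y_{z,y}$ and general
$x\in\PP C_z$, the lines $zx,zu,zu'$ are independent.
\item[(iv)] There is a twisting embedding $\PP^1\times\PP^1\to X$ of
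bidegree $(1,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(i):} Compare \cite[Thm.~2.1]{HRS}. Fix $x$ and vary $F$. If
$F_1,\dots,F_{j-1}$ is a regular sequence, every component of its zero
locus in $\PP^{n-1}$ projects finitely onto $\PP^{n-j}$. So vanishing on a
component imposes at least $\binom nj\geq n$ conditions on $F_j$. Together
with $F(x)=0$, these are more than $n$ conditions.

\textbf{(ii):} By (i), both parameter spaces have pure expected dimension,
and pairs of equal lines have codimension $N-d-2$. Fix $k\leq2$ distinct
concurrent lines, and vary $F$ among the forms vanishing on them. The
$N-k-1$ partial derivatives normal to their span restrict to arbitrary
forms of degree $d-1$ on the union of the lines. These fail to span a
space of dimension $k(d-1)+1$ in codimension $N-kd-1\geq2$. Now count
dimensions in the incidence variety. It follows also that $C_z$ is integral
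for general $z$.

\textbf{(iii):} The five points $z,x,u,u',y$ are linearly independent,
since $\dim Y_{z,y}\geq3$ and $\dim\PP C_z\geq5$. Five independent points,
together with a form vanishing on $zx,zu,zu',uy,u'y$, vary in an
irreducible variety. So one example suffices. Take the first five basis
vectors, in the order above, and
$$
F=x_0^{d-2}x_1x_2+x_0^{d-1}x_4+\sum_{j\geq5}x_jh_j(x_0,\dots,x_3).
$$
On the three lines through $z$, the derivatives with respect to
$x_1,x_2,x_4$ are independent, and $N-5$ further derivatives are arbitrary.
Since $N-2\geq3d-2$, general $h_j$ give an example.

\textbf{(iv):} As in \cite[\S6]{S}, take the Segre quadric and
$$
F=(x_0x_3-x_1x_2)x_3^{d-2}+\sum_{j\geq4}x_jh_j(x_0,\dots,x_3).
$$
Since $N\geq d^2$, for general $h_j$ the derivatives span $R_{d-1,d-1}$. By
the Jacobian criterion the quadric deforms with $F$.
\end{proof}

\begin{prop}\label{prop-flat}
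For all $e\geq1$ and all nonzero $x\in\hX$, the scheme $Z_e(x)$ has
dimension $e(N-d)$. The points of $Z_e$ that are not $\min(e,2)$-free have
codimension at least $2$. Hence $Z_e$, and $Z_e(x)$ for general $x$, are
integral complete intersections.
\end{prop}

\begin{proof}
Substitute $f=\sum\epsilon^{i^2}a_it^i$, and divide each coefficient of
$F(f)$ by the smallest power of $\epsilon$ that can occur in it. At
$\epsilon=0$, the coefficient of $t^\mu$ with $di\leq\mu\leq d(i+1)$ becomes
that of $F(a_it^i+a_{i+1}t^{i+1})$. So the equations degenerate to those of
the scheme of chains $(a_0,\dots,a_e)$ with $F$ vanishing on the span of
each consecutive pair. All the loci in question are cones, where on
$Z_e(x)$ the variable $a_i$ has weight $i$. By semicontinuity it suffices
to bound their dimensions at $\epsilon=0$.

Choose the $a_i$ in order. If $a_i\neq0$, then $a_{i+1}$ has $N-d$
parameters by Lemma~\ref{lem-lines}(i), or one parameter if it is
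proportional to $a_i$. If $a_i=0$, then $a_{i+1}$ has $N-1$ parameters, and
$N-1\leq2(N-d)-2$. This gives the dimension. It also shows that chains with
a linearly dependent consecutive pair have codimension at least $2$. By
Lemma~\ref{lem-lines}(ii), outside codimension $2$ all the lines are free
and the first two are independent. This settles $e=1$.

For $e\geq2$, being $2$-free means that the Jacobian matrix of the equations
$0<\mu<de$ with respect to $a_1,\dots,a_{e-1}$ is surjective. For a chain,
$a_i$ occurs only in equations with $\mu<d(i+1)$. Independence makes the
block of $a_1$ surjective on $0<\mu<2d$. Freeness makes the block of $a_i$
surjective on $di\leq\mu<d(i+1)$. So the matrix is surjective.
\end{proof}

\begin{prop}\label{prop-irred}
For $e\geq2$, the morphism $\ev:\Mbar_{0,2}(X,e)\to X\times X$ is
surjective, and its general fiber is normal and irreducible.
\end{prop}

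\begin{proof}
By Proposition~\ref{prop-flat}, evaluation at one marked point is flat on
every space of maps with irreducible domain. Build a nodal curve one
component at a time. It follows that a stratum with $\delta$ nodes has
dimension $\delta$ less than the expected dimension of $\Mbar_{0,2}(X,e)$,
and that it is flat over the moduli of each component. The stack
$\Mbar_{0,2}(X,e)$ is the zero locus of a section of a bundle of rank $de+1$
on the smooth stack $\Mbar_{0,2}(\PP^n,e)$. So it is an irreducible local
complete intersection.

The morphism $\ev$ is smooth wherever $H^1(T_X(-x-y))=0$; here $x,y$ also
denote the marked points. In the open stratum this holds outside
codimension $2$. At a generic point of the boundary, both components are
free, and those of degree at least $2$ are $2$-free. If both are lines, they
are independent. So the vanishing holds there too, unless both marked points
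lie on a component of degree at most $1$. Such divisors do not dominate
$X\times X$. Thus the geometric generic fiber is a local complete
intersection that is smooth in codimension $1$, and so it is normal.

Its irreducible components are disjoint, and the Galois group permutes them
transitively. For $z\in Y_{x,y}$, consider the line $xz$ followed by the
cover $t\mapsto t^{e-1}$ of the line $zy$. These maps form an irreducible,
nonempty, Galois stable subset. Hence there is exactly one component.
Finally, $\ev$ is proper and dominant.
\end{proof}

Let $x,y$ be general. Denote by $M_e^\circ(x,y)\subset M_e(x,y)$ the open
set of maps with trivial automorphism group scheme and with
$H^1(T_X(-x-y))=0$. It is a smooth quasi-projective variety, and its boundary
has normal crossings. For $0<i<e$, denote by $\Delta_i$ the divisor of maps
having a node that separates $x$ from $y$, with degree $i$ on the side of
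$x$. There is at most one such node, so $\Delta_i$ is smooth in
$M_e^\circ(x,y)$. The corresponding divisor in $\Mbar_{0,2}(X,e)$ is
irreducible by Proposition~\ref{prop-flat}.

\begin{lem}\label{lem-teeth}
Through a general point of any component of $\Delta_i$ there is a free
curve in $M_e^\circ(x,y)$ that is transverse to $\Delta_i$ at that point.
\end{lem}

\begin{proof}
A cover of the quadric in Lemma~\ref{lem-lines}(iv) gives a twisting
surface $g$ of bidegree $(i,e-i)$ that is unramified at $(0,0)$ and
$(\infty,\infty)$. Consider the pencil of curves $D_v=\{s=vt\}$ of class
$(1,1)$, marked at these two base points. Every component of every $D_v$ has
two special points and is unramified at one of them. So the maps
$g|_{D_v}$ have no automorphisms. The divisor of marked points on $D_v$ is
cut out by another member of the pencil. Since $g$ is twisting,
$H^1(D_v,E(-x-y))=0$. So the pencil is a complete curve in $M_e^\circ$. It is
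transverse to $\Delta_i$ at $v=0$, because its total space is smooth at the
node of $D_0$.

Since $H^1(E(-1,-1))=0$, the map $g\mapsto g|_{D_v}$ is smooth for each $v$.
For $v=0$ this shows that the pencils pass through general points of
$\Delta_i$, over general $x,y$. For $v=1$ it shows that the tangent bundle of
$M_e^\circ$ is generically generated by sections along the pencil. So the
pencil is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
By Proposition~\ref{prop-irred}, it remains to find a very free curve in
$M_e^\circ(x,y)$. Once there is one, any finite set of general points of
$M_e^\circ(x,y)$ and of $\Delta_1$ lies on a very free curve. To see this,
attach the curves of Lemma~\ref{lem-teeth} to a sufficiently free curve, and
smooth while fixing the points, cf.~\cite[II.7.6, IV.3.9]{K}.

For $e=2$ use Lemma~\ref{lem-conics}. The complement of $M_2^\circ$ has
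codimension at least $2$, so a general very free curve avoids it. Now let
$e\geq3$, and assume the result for $e-1$.

\textbf{Step 1: Three curves in the boundary.}
Let $z\in\PP C_x$ be general. Denote by $A\subset\Delta_1$ the set of maps
consisting of the line $xz$ followed by a member of $M^\circ_{e-1}(z,y)$.
Choose general points $\zeta,\zeta'$ of $A\cap\Delta_2$. Thus $\zeta$
consists of lines $xz$ and $zu$ and a curve $f$ of degree $e-2$ from $u$ to
$y$, and similarly for $\zeta'$. The points $u,u'$ are general in $Y_{z,y}$
if $e=3$, and general in $\PP C_z$ if $e>3$. In both cases $zx,zu,zu'$ are
independent by Lemma~\ref{lem-lines}(iii).

Denote by $B\subset\Delta_2$ the set of members of $M_2^\circ(x,u)$ followed
by $f$. Define $B'$ in the same way from $\zeta'$. By the flatness in
Proposition~\ref{prop-flat}, $(x,z,u)$ is a general chain of two lines, and
general points of $A$ and of $B,B'$ are general points of $\Delta_1$ and of
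$\Delta_2$. Each of $A,B,B'$ is open in a fiber of a projection of its
divisor $\Delta_i$, and the projection is smooth along it. So its normal
bundle in $\Delta_i$ is trivial. For $A$ the projection is the map to
$\PP C_x$ that records $z$.

By induction there are very free curves $R\subset A$, $S\subset B$ and
$S'\subset B'$, each through a general point, with $\zeta\in R\cap S$ and
$\zeta'\in R\cap S'$. They are free in $\Delta_1$, $\Delta_2$ and $\Delta_2$.
Join them at $\zeta$ and $\zeta'$. To each of them attach many teeth from
Lemma~\ref{lem-teeth}, transverse to its divisor. Denote the resulting tree
by $T$. By Lemma~\ref{lem-tree} it suffices to show that every
$\omega\in H^0(T,\Omega_{M_e^\circ})$ is zero.

\textbf{Step 2: Vanishing.}
Since $R$ is very free in $A$, the image of $\omega$ in
$H^0(R,\Omega_{\Delta_1})$ is the pullback of a constant covector on
$\PP C_x$ at $z$. Regard it as $\eta\in V^\vee/\Gamma(zx)$. Since $S$ is very
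free in $B$, the covector $\omega(\zeta)$ annihilates $T_\zeta B$. This
contains the tangent space of $B\cap\Delta_1$, which is $T_zY_{x,u}$. So
$\eta$ lies in the image of $\Gamma(zu)$. For the same reason it lies in the
image of $\Gamma(zu')$. By independence, $\eta=0$.

So $\omega|_R$ is a section of the conormal bundle of $\Delta_1$. But
$\omega$ annihilates the tangent direction of every tooth, since $\PP^1$ has
no regular $1$-forms. Hence $\omega|_R$ vanishes wherever a tooth is
attached. With enough teeth, $\omega|_R=0$. The image of $\omega$ in
$H^0(S,\Omega_{\Delta_2})$ now vanishes at $\zeta$. It is zero because $S$ is
free in $\Delta_2$. As before, $\omega|_S=0$, and likewise $\omega|_{S'}=0$.
Finally $\omega$ vanishes on the teeth, because they are free.
\end{proof}

\section{A dimension estimate}\label{sec-dim}

From now on $X$ is an arbitrary smooth hypersurface. Denote by $\nu$ the
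codimension of $\{G=0\}$ in $V$. This cone meets $\hX$ only at the origin, so
$\nu\geq n$. If $p\nmid d$, then $\nu=n+1$.

\begin{notat}
Let $r$ be $1$ or $2$, let $\be=(e_1,\dots,e_r)$, and let $\ba=(a,\dots,a)$
for an integer $a\geq0$. Define
$\partial_g^\ba:V\otimes R_{\be-\ba}\to R_{d\be-\ba}$ as before, for all
$g\in V\otimes R_\be$. For $\alpha\in R_{d\be-\ba}^\vee$, put
$$
\Sigma_\alpha=\{g\in V\otimes R_\be\ :\ \alpha\circ\partial_g^\ba=0\}.
$$
This cone is defined by forms of degree $d-1$. Denote by $\mc{A}_\rho$ the
closed cone of those $\alpha$ for which $\Sigma_\alpha$ has codimension at
most $\rho$.
\end{notat}

\begin{lem}\label{lem-rank}
Let $0<\kappa<\nu/d^r$. If the $e_i$ are large in terms of $a,d,\nu,\kappa$,
then $\dim\mc{A}_\rho\leq\rho/\kappa$ for every $\rho\geq 0$.
\end{lem}

\begin{proof}
Write monomials as $t^\mu$ with $\mu\in\mathbb{Z}^r$, and put $k=d-1$. Use
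coordinates $\beta_\mu=\epsilon^{|\mu|^2}\alpha(t^\mu)$, where $|\cdot|$ is
the Euclidean norm. In these coordinates the flat limit of $\mc{A}_\rho$ at
$\epsilon=0$ is a cone of the same dimension. So it contains a point whose
support $T$ has $\#T\geq\dim\mc{A}_\rho$. Lift this point to a valuation
ring dominating $K[\epsilon]_{(\epsilon)}$. This gives a point $\alpha$ of
$\mc{A}_\rho$ over the fraction field, with all $\beta_\mu$ integral and
with $\beta_\mu$ a unit for $\mu\in T$.

A \emph{matching} is a product $m\mapsto m'$ of $r$ strictly increasing
functions, the $i$-th from a set of integers in $[0,e_i]$ to the integers in
$[0,e_i-a]$. Given a matching, denote by $L$ the set of $m$ in its domain
with $km+m'\in T$. We claim that
\begin{equation}\label{eq-match}
\rho\geq\nu\cdot\#L .
\end{equation}
There is a function $\chi$ on the domain, with values in
$\frac12\mathbb{Z}$, such that for each $m$ the function
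$u\mapsto\chi(u)-u\cdot m'$ has its unique minimum at $u=m$. In one variable,
give $\chi$ the slope $(m_1'+m_2')/2$ between consecutive points $m_1<m_2$.
In two variables, add two such functions. Restrict the equations of
$\Sigma_\alpha$ to the linear space of all
$$
g=\sum_{u\in L}\epsilon^{k|u|^2+2\chi(u)}v_ut^u,\qquad v_u\in V .
$$
For $m\in L$ consider the vector equation $\alpha(t^{m'}G(g))=0$. A term
involving $v_{u_1},\dots,v_{u_k}$ carries a factor $\beta_\mu$ and the power
of $\epsilon$ with exponent
\begin{multline*}
\sum_l\bigl(k|u_l|^2+2\chi(u_l)\bigr)-\Bigl|\sum_l u_l+m'\Bigr|^2\\
=\sum_{l<l'}|u_l-u_{l'}|^2+2\sum_l\bigl(\chi(u_l)-u_l\cdot m'\bigr)-|m'|^2 .
\end{multline*}
This is smallest exactly when all $u_l$ equal $m$. As $\beta_{km+m'}$ is a
unit, the equation specializes to $G(v_m)=0$. These equations define a cone
of codimension $\nu\cdot\#L$ in $V^L$. By semicontinuity, $\Sigma_\alpha$
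meets our linear space in at least this codimension. Since $\Sigma_\alpha$
is a cone, \eqref{eq-match} follows.

Now choose the matching at random. In one variable, choose $0\leq h<d$ and
$0\leq j\leq e-a-d$ uniformly. Let $h'\equiv h\pmod d$ satisfy
$-a-d<h'\leq-a$. Put
$$
m'=m+h\quad(0\leq m\leq j),\qquad m'=m+h'\quad(j+h-h'<m\leq e).
$$
This is a matching. An integer $\mu\in[0,de-a]$ congruent to $h$ modulo $d$
has the form $km+m'$ for all but at most $h-h'<a+2d$ values of $j$. So each
$\mu$ is attained with probability at least $1/d-o(1)$, uniformly in $\mu$ as
$e\to\infty$. With independent choices in the $r$ variables, the expected
value of $\#L$ is at least $(d^{-r}-o(1))\#T$. Apply \eqref{eq-match}.
\end{proof}

The next proof uses the Hooley--Katz estimate \cite{Ho},
\cite[Thm.~6.1]{GL}. If a projective hypersurface over $\FF_q$ has degree
$d$, dimension $m$, and singular locus of dimension at most $\sigma$, where
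$-1\leq\sigma\leq m-2$, then it has
$\#\PP^m(\FF_q)+O(q^{(m+\sigma+1)/2})$ points. The constant depends only on
$m$ and $d$.

\begin{prop}\label{prop-count}
Assume $\nu>3d^r$ and fix $a$. If the $e_i$ are large, then $Z_\be$ is an
integral complete intersection. For $j\geq1$, the locus in $Z_\be$ where
$\partial_g^\ba$ has corank at least $j$ has codimension greater than $j$.
\end{prop}

\begin{proof}
Fix $\kappa$ with $3<\kappa<\nu/d^r$. Take $\be$ so large that
Lemma~\ref{lem-rank} holds both for the twist $0$ and for the twist $a$. Put
$D=\dim(V\otimes R_\be)$ and $c=\dim R_{d\be}$. Let
$\Sigma\subset V\otimes R_\be$ be a cone of codimension $\rho$ defined by
forms $H_1,\dots,H_l$ of degree $d-1$. We first prove that
\begin{equation}\label{eq-dim}
\dim(Z_\be\cap\Sigma)\leq D-c-\rho+2\rho/\kappa .
\end{equation}
Spread out over a finitely generated ring. Specialize to a closed point at
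which $\nu$, $\rho$ and the left side are unchanged. So assume that
everything is defined over $\FF_q$, and let $q$ grow. For a nontrivial
additive character $\psi$,
$$
q^c\,\#(Z_\be\cap\Sigma)(\FF_q)=\#\Sigma(\FF_q)+\sum_{[\alpha]}S_\alpha,
\qquad
S_\alpha=\sum_{\lambda\neq0}\ \sum_{g\in\Sigma(\FF_q)}
\psi\bigl(\lambda\,\alpha(F(g))\bigr),
$$
where $[\alpha]$ runs over the lines in $R_{d\be}^\vee$. Trivially
$S_\alpha=O(q^{D+1-\rho})$. Also $S_\alpha$ is the average over
$\gamma\in\FF_q^l$ of
$$
q\,\#\Bigl\{g\in\FF_q^D\ :\ \alpha(F(g))+\sum\gamma_iH_i(g)=0\Bigr\}-q^D .
$$
Denote by $\rho'$ the codimension of $\Sigma_\alpha$, for the twist $0$. By
Lemma~\ref{lem-rank}, $\rho'>3$. The hypersurface above has part at infinity
$\alpha(F(g))=0$, whose singular locus lies in $\PP\Sigma_\alpha$. So the
singular locus of its projective closure has dimension at most $D-\rho'$.
The Hooley--Katz estimate, applied to the closure and to the part at
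infinity, gives $S_\alpha=O(q^{D+1-\rho'/2})$. By Lemma~\ref{lem-rank} there
are $O(q^{\rho'/\kappa-1})$ lines $[\alpha]$ with a given $\rho'$. Since
$$
\rho'/\kappa-\max(\rho,\rho'/2)\leq2\rho/\kappa-\rho ,
$$
the Lang--Weil estimate gives \eqref{eq-dim}.

The case $\rho=0$ shows that $Z_\be$ is a complete intersection of dimension
$D-c$. Next consider pairs $(g,\alpha)$ with
$0\neq\alpha\in R_{d\be-\ba}^\vee$ and $g\in Z_\be\cap\Sigma_\alpha$. By
Lemma~\ref{lem-rank}, the codimension $\rho$ of $\Sigma_\alpha$ is positive.
The pairs with a given $\rho$ have dimension at most
$$
\rho/\kappa+D-c-\rho+2\rho/\kappa<D-c .
$$
Over a point of corank $j$ the fiber has dimension $j$, which gives the bound
on the codimension. For the twist $0$ it says that $Z_\be$ is smooth in
codimension $1$. So $Z_\be$ is integral.
\end{proof}

\begin{cor}\label{cor-pairs}
Assume $\nu>3d$, and let $e$ be large. Denote by
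$W_1\subset Z_e\times Z_e$ the scheme of pairs that agree at $t=0$, and by
$W_2$ the scheme of pairs that agree at $0$ and $\infty$. Each $W_m$ is an
integral, factorial complete intersection. Outside codimension $4$ in $W_m$,
both members of the pair are $2$-free.
\end{cor}

\begin{proof}
Counting equations, every component of $W_m$ has dimension at least
$w=2\dim Z_e-m(N-1)$. Put $j=2N+4$. Write $f=Pf_0$, where $P$ is a binary
form of degree $k$ and $f_0$ has no base points. By
Proposition~\ref{prop-count} for $Z_{e-j}$, the locus $k\geq j$ has
codimension at least $j$. If $k<j$ and $f_0$ is not $2$-free, then $f_0^*E$
has a summand of degree at most $0$. So $\partial_{f_0}^{j+1}$ has corank at
least $j$, and again the codimension is at least $j$. Pairs with a member in
one of these loci have dimension at most $w-4$.

Stratify the other pairs by the degrees $k,k'$ of their base divisors and by
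the set of marked points at which they vanish. Let $i$ be the size of this
set, so that $i\leq k,k'$. A $2$-free curve moves freely at the remaining
marked points. So the stratum has dimension at most
$$
w-(k+k')(N-d-1)-2i+i(N-1).
$$
If $i>0$, this is at most $w-(N-2d+1)\leq w-4$. If $i=0$ and $k+k'>0$, it is
at most $w-(N-d-1)\leq w-4$. The stratum $k=k'=0$ is smooth of dimension $w$.
So $W_m$ is a complete intersection cone that is smooth in codimension $3$.
It is factorial by Grothendieck's theorem \cite[XI.3.14]{SGA2}.
\end{proof}

\section{A twisting cone}\label{sec-cone}

\begin{hyp}\label{hyp-large}
In this section and the next, $N>d^2$, and $p=0$ or $p>d$. In particular
$\nu=N>3d$.
\end{hyp}

Fix a general point $w\in X$, and use the coordinates of
Notation~\ref{notat-basic} at $w$. Put $U=\{F_1=0\}\subset V/w$. The scheme
$L$ of lines through $w$ is defined in $\PP U=\PP^{N-3}$ by $F_2,\dots,F_d$.
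It is not known to be smooth, and the following lemma is the substitute.

\begin{lem}\label{lem-avoid}
The scheme $L$ is an integral complete intersection. For general $y,z\in L$,
the line $yz$ is not in $L$, and every conic in $L$ through $y$ and $z$,
irreducible or not, lies in the smooth locus of $L$.
\end{lem}

\begin{proof}
\textbf{Step 1: The singular locus.}
For $[\beta]\in\PP R_{d-1}^\vee$, consider the cone of $f\in Z_1$ with
$\beta(G(f))=0$. Its dimension is upper semicontinuous in $\beta$ and
invariant under $\mathrm{GL}_2$. So it is largest at a point fixed by a Borel
subgroup. By Hypothesis~\ref{hyp-large}, such a $\beta$ is evaluation at a
point of $\PP^1$. Then $f$ vanishes at that point, and the cone has dimension
$N-1$. Thus the pairs $(f,[\beta])$ have dimension at most $N+d-2$. Divide by
the $3$-dimensional group that fixes $t=0$, and take the fiber over the
general point $w$. The result has dimension at most $d-3$. Hence the locus
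$\Xi_j\subset L$ where the Jacobian matrix has corank $j\geq1$ satisfies
$$
\dim\Xi_j\leq d-2-j .
$$
In particular $L$ is an integral complete intersection of dimension $N-d-2$,
and its singular locus $\Xi$ has dimension at most $d-3$.

\textbf{Step 2: Linear sections.}
We show by induction on $i\leq d-1$ that every linear space of codimension
$i$ in $\PP U$ meets $L$ properly, in a scheme whose singular locus has
dimension at most $d-3+i$. Let $Y$ be such a section with $i\leq d-2$. Its
singular locus has codimension at least $N-4d+5\geq3$. So $Y$ is integral,
and it spans its linear space. Thus every hyperplane $H$ of that space meets
$Y$ properly. Suppose the singular locus of $Y\cap H$ has dimension at least
$d-1+i$. Then it contains a complete curve in the smooth locus of $Y$. Along
this curve $H$ gives a nonzero section of the twisted conormal bundle
$\bigoplus_{j=2}^d\OO(1-j)$, which is impossible.

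\textbf{Step 3: Lines.}
Denote by $\mathbb{T}_u\subset\PP U$ the embedded tangent space of $L$ at $u$.
For $u\in\Xi_j$ it has codimension $d-1-j$. By Step 2, the union of the
$\mathbb{T}_u\cap L$ over $u\in\Xi_j$ has codimension at least $1$ in $L$.
Every line in $L$ through $u$ lies in $\mathbb{T}_u$. So no line in $L$
through a general point meets $\Xi$.

\textbf{Step 4: Conics.}
By Step 2, the projection $\pi:L\dashrightarrow\PP^{d-2}$ from
$\mathbb{T}_y$ is dominant. So a general $z$ satisfies $z\notin\mathbb{T}_y$
and $\pi(z)\notin\pi(\Xi\setminus\mathbb{T}_y)$. The first condition shows
that $yz\not\subset L$. A singular conic through $y,z$ is therefore a line
through $y$ and a line through $z$, and Step 3 applies. The plane of a smooth
conic through $y,z$ meets $\mathbb{T}_y$ exactly in the tangent line at $y$.
So every point of the conic other than $y$ lies outside $\mathbb{T}_y$ and
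maps to $\pi(z)$. Hence it is not in $\Xi$.
\end{proof}

\begin{defn}
A \emph{twisting quadric} is a pair $(\iota,Q)$, where $\iota:K^4\to V$ is
injective and $Q$ is a nonzero quadratic form dividing $F\circ\iota$, such
that on $S=\{Q=0\}$ the map
$$
V\to H^0(S,\OO_S(d-1)),\qquad v\mapsto G\cdot v,
$$
is surjective. Denote its kernel by $\mc{K}_S$.
\end{defn}

By the Jacobian criterion, the scheme $\mc{Q}$ of twisting quadrics is smooth
over the space of forms $Q$.

\begin{prop}\label{prop-cone}
There is a twisting quadric of rank $3$.
\end{prop}

\begin{proof}
Let $\widehat L\subset U$ be the cone over $L$, and let $(y,z)$ be the generic
point of $\widehat L\times\widehat L$. For $[\lambda:v]\in\PP^{N-2}$, with
$v\in U$, put $\gamma=\lambda y+vt+\lambda zt^2$. For $2\leq j\leq d$ and
$0<i<2j$, the coefficient of $t^i$ in $F_j(\gamma)$ is divisible by
$\lambda^{|j-i|}$. The quotients are $d^2-1\leq N-2$ forms with degrees between
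$1$ and $d$. Add linear forms until there are $N-2$ equations. The refined
intersection product \cite[Ch.~2]{F} is a zero-cycle on their zero scheme,
and its degree is the product of the degrees. This is prime to $p$. So the
zero scheme has a point over a separable extension of $K(y,z)$.

If $\lambda\neq0$ at this point, then $\gamma$ is a smooth conic in $L$,
because $yz\not\subset L$. If $\lambda=0$, the equations say that the lines
$yv$ and $vz$ lie in $L$. In both cases we obtain a reduced conic $C$ through
$y$ and $z$, which lies in the smooth locus of $L$ by Lemma~\ref{lem-avoid}.
It moves, with fixed domain, in a family \'etale over
$\widehat L\times\widehat L$. Take a general member of this family.

Denote by $E'$ the kernel of
$U\otimes\OO_C(1)\to\bigoplus_{j=2}^d\OO_C(j)$. Differentiating the family
shows that $H^0(E')\to E'_y\oplus E'_z$ is surjective. So $E'$ is globally
generated on each component of $C$, and $H^1(E')=0$. Hence
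$H^1(E'(-y-z))=0$. Since $\OO_C(y+z)\cong\OO_C(1)$, the derivatives of
$F_2,\dots,F_d$ give a surjection
$U\to\bigoplus_{j=2}^dH^0(\OO_C(j-1))$. For the cone $S\subset X$ over $C$
with vertex $w$,
$$
H^0(\OO_S(d-1))=\bigoplus_{j=1}^dx_0^{d-j}H^0(\OO_C(j-1)),
$$
and $F_1$ accounts for the summand $j=1$. So $S$ is a twisting quadric of
rank $2$ or $3$. As $\mc{Q}$ is smooth over the space of forms, $S$ deforms
to one of rank $3$.
\end{proof}

Denote the basis of $K^4$ by $\xi_0,\dots,\xi_3$ and the coordinates by
$u_0,\dots,u_3$. Assume the cone is given by $Q_0=u_1u_3-u_2^2$. Denote by
$\ell\subset X$ its ruling $u_2=u_3=0$. Consider the twisting quadrics with
the same $\iota(\xi_0),\iota(\xi_1)$ and with $Q\in(u_2,u_3)$. The map
\begin{equation}\label{eq-jac}
(v_2,v_3)\mapsto u_2\,G\cdot v_2+u_3\,G\cdot v_3
\end{equation}
surjects onto the forms of degree $d$ on $S$ that vanish on $\ell$. So this
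scheme is smooth over the space of such $Q$. Denote by $\mc{Q}_\ell$ its
connected component containing the cone.

\begin{prop}\label{prop-span}
The spaces $\mc{K}_S$, for smooth $S$ in $\mc{Q}_\ell$, span
$\Gamma(\ell)^\perp$.
\end{prop}

\begin{proof}
They are contained in $\Gamma(\ell)^\perp$. Suppose $\eta\in V^\vee$
annihilates all of them. Since $\mc{Q}_\ell$ is integral, $\eta$ annihilates
the whole subbundle $\mc{K}\subset V\otimes\OO_{\mc{Q}_\ell}$.

Let $(\iota,Q_0)$ be any point of $\mc{Q}_\ell$ over $Q_0$. Over
$K[\epsilon]/(\epsilon^2)$, the form
$Q_\epsilon=u_1u_3-(u_2-\epsilon u_0)^2$ still lies in $(u_2,u_3)$. By
smoothness it lifts to a point $(\iota_\epsilon,Q_\epsilon)$. The derivative of
$Q_\epsilon$ along $\xi_0+\epsilon\xi_2$ is zero, so the derivative of
$F\circ\iota_\epsilon$ along it is a multiple of $Q_\epsilon$. Thus
$\iota(\xi_0)+\epsilon\,\iota(\xi_2)$ is a section of $\mc{K}$, and
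$\eta(\iota(\xi_2))=0$.

This holds on the whole fiber over $Q_0$, which is smooth. So $\eta(v_2)=0$
for every tangent vector of the fiber, that is, for every $(v_2,v_3)$ in the
kernel of \eqref{eq-jac}. Now let $v_2\in\Gamma(\ell)^\perp$. Then
$G\cdot v_2\in(u_2,u_3)$. As $u_2^2=u_1u_3$ on the cone, $u_2\,G\cdot v_2$ is
divisible by $u_3$ there. Since the cone is twisting, some $v_3$ completes
$v_2$ to an element of the kernel. So $\eta$ annihilates $\Gamma(\ell)^\perp$.
\end{proof}

The passage from spanning to very twisting follows the comb construction of
\cite{HS} and \cite[\S5]{S}.

\begin{prop}\label{prop-good}
For every large $k$ there is a $(2,1)$-free surface of bidegree $(k,1)$.
There is also a surface that is both $(2,1)$-free and $(1,2)$-free.
\end{prop}

\begin{proof}
Consider the smooth quadrics in the component of $\mc{Q}$ that contains the
cone. The choice of a ruling defines a double cover, given by a square root
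of the discriminant. The discriminant has a simple zero at the cone, so the
cover is connected. Therefore the parametrizations $g\in Z_{1,1}$ of these
quadrics form an irreducible family of twisting surfaces, stable under
exchanging $t$ and $s$. Their covers of bidegree $(e,b)$ form an irreducible
set of smooth points of $Z_{e,b}$. Denote by $\mc{Z}_{e,b}$ the irreducible
component containing them.

By Proposition~\ref{prop-span}, for large $k$ there are smooth
$S_1,\dots,S_k$ in $\mc{Q}_\ell$ whose kernels span $\Gamma(\ell)^\perp$.
Parametrize them by $g_1,\dots,g_k$, with the same parametrization $g_i(0,s)$
of $\ell$. Let $T$ be a comb with $k$ teeth. Define $g:T\times\PP^1\to X$ by
$g_i$ over the $i$-th tooth and by $\ell$ over the handle. Then $H^1(E)=0$.

All fibers over $T$ are free lines. So the direct image $\mc{E}$ of $E(0,-1)$
is a vector bundle on $T$, and there is no higher direct image. On the handle,
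$\mc{E}$ is trivial with fiber $\Gamma(\ell)^\perp$. On the $i$-th tooth it is
globally generated, because $g_i$ is twisting, and it contains
$\mc{K}_{S_i}\otimes\OO(1)$. A section of $\mc{E}^\vee$ annihilates each
$\mc{K}_{S_i}$. So it vanishes on the handle, and then on the teeth. By duality
$H^1(T,\mc{E}\otimes\omega_T)=0$. Hence a general smoothing of $g$ is
$(2,1)$-free.

The possible tuples $(g_1,\dots,g_k)$ form an irreducible set of smooth points
in the family of Remark~\ref{rmk-basic}(iii). When all $g_i$ are equal, $g$ is a
limit of covers of $g_1$. So the smoothings lie in $\mc{Z}_{k,1}$. Their covers
of bidegree $(k,k)$ are $(2,1)$-free and lie in $\mc{Z}_{k,k}$. This component
is stable under exchanging $t$ and $s$. So its general point is both
$(2,1)$-free and $(1,2)$-free.
\end{proof}

\section{Removing the last obstruction}\label{sec-22}

\begin{prop}\label{prop-22}
Under Hypothesis~\ref{hyp-large}, there are $(2,2)$-free surfaces of bidegree
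$(e,b)$ for all large $e$ and $b$.
\end{prop}

\begin{proof}
For a map $g$ from a curve or a surface to $X$, put $H(g)=H^1(g^*E^\vee)$. On a
product of combs this is Serre dual to $H^1(E\otimes\omega)$. Call a surface
\emph{good} if it is $(2,1)$-free and $(1,2)$-free. Good surfaces exist by
Proposition~\ref{prop-good}. Denote by $h$ the minimum of $\dim H(g)$ over good
surfaces of all bidegrees. Call a good surface \emph{optimal} if it attains the
minimum. This is an open condition. By Remark~\ref{rmk-basic}(ii), covers of
optimal surfaces are optimal. So we may fix a bidegree $(e,b)$ of an optimal
surface, with $e$ and $b$ large. Steps 1--4 show that $h=0$.

\textbf{Step 1: Gluing.}
Let $B$ and $C$ each have one or two components. Let $g:B\times C\to X$ be
optimal on every component. We claim that restriction from $H(g)$ to any
component is bijective.

By Remark~\ref{rmk-basic}(iv), $E\otimes\omega$ has a filtration beginning with
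$E(-2,-2)$ on the chosen component. The other graded pieces are twists of $E$ by
$(-2,-1)$, $(-1,-2)$ or $(-1,-1)$ on the other components. These have no $H^1$.
By duality the restriction is injective. The same sequences show that $g$ can be
smoothed and that a general smoothing is good. So $\dim H(g)\geq h$ by
semicontinuity, which proves the claim.

Also, if $g$ is good and $f=g(t,0)$, then $H(g)\to H(f)$ is injective. Indeed
$H^1(E^\vee(0,-1))$ is dual to $H^1(E(-2,-1))=0$.

\textbf{Step 2: Pairs of curves.}
Denote by $\mc{P}$ the smooth scheme of pairs $(g_1,g_2)$ of optimal surfaces
of bidegree $(e,b)$ with $g_1(0,s)=g_2(0,s)$. It contains the diagonal.
Restriction to $s=0$ is a morphism from $\mc{P}$ to the scheme $W_1$ of
Corollary~\ref{cor-pairs}. It is smooth, since $H^1(E(0,-1))=0$ on
$g_1\cup g_2$. Denote its open image by $\mc{U}$.

Restricting one pair to all values of $s$ gives a complete curve of positive
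degree in $\PP\mc{U}$. As $W_1$ is factorial, every divisor in $\PP W_1$ meets
this curve. So the complement of $\mc{U}$ has codimension at least $2$.

Fix a general $f_1\in Z_e$ and put $x=f_1(0)$. The fiber of $W_1$ over $f_1$ is
the complete intersection $Z_e(x)$. Denote by $Z^\circ$ its $2$-free locus, and
by $\mc{U}_1\subset Z^\circ$ its intersection with $\mc{U}$. Their complements
in $Z_e(x)$ have codimension at least $4$ and $2$ respectively.

\textbf{Step 3: A section.}
Let $f_2\in\mc{U}_1$, and choose $(g_1,g_2)\in\mc{P}$ over $(f_1,f_2)$. Denote by
$\Lambda$ the image of $H(g_1\cup g_2)$ in $H(f_1)\oplus H(f_2)$. By Step 1,
$\Lambda$ has dimension $h$, and both of its projections are injective.

The space $\Lambda$ does not depend on $(g_1,g_2)$. To see this, glue two
choices along $s=0$, and apply Step 1 to the resulting four components. In the
same way, the image of $\Lambda$ in $H(f_1)$, which is the image of $H(g_1)$,
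depends only on $f_1$.

Suppose $h>0$, and fix $\eta\neq0$ in that image. For each $f_2\in\mc{U}_1$ there
is a unique $\sigma(f_2)\in H(f_2)$ with $(\eta,\sigma(f_2))\in\Lambda$, and it is
nonzero. The spaces $H(f_2)$ form a vector bundle $\mc{H}$ on $Z^\circ$. On the
fiber of $\mc{P}$ over $f_1$, which is smooth, the spaces $H(g_1\cup g_2)$ have
constant dimension. So they form a vector bundle, and the pullback of $\sigma$
is regular. This fiber is smooth and surjective over $\mc{U}_1$. By descent,
$\sigma$ is a regular section of $\mc{H}$ on $\mc{U}_1$. It extends to $Z^\circ$
by normality.

Let $\Gm$ act on $Z_e(x)$ and on $\mc{H}$ by $t\mapsto\lambda t$.
Reparametrizing $g_2$ in this way does not change the isomorphism class of
$g_1\cup g_2$, and it is the identity on $g_1$. So $\sigma$ is invariant.

\textbf{Step 4: There are no invariant sections.}
Write $f_2=x+\sum_{i=1}^ea_it^i$. By Serre duality, $H(f_2)^\vee$ is the space of
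forms $\dot f\,dt/t$ with $\dot f=\sum_{i=1}^{e-1}\dot a_it^i$ and
$G(f_2)\cdot\dot f=0$. So on $Z^\circ$ there is an exact sequence
$$
0\to\OO^{de-1}\to\OO^{N(e-1)}\to\mc{H}\to0 .
$$
The scheme $Z_e(x)$ is affine and Cohen--Macaulay, and the complement of
$Z^\circ$ has codimension at least $3$. Hence $H^1(Z^\circ,\OO)=0$, and all
functions on $Z^\circ$ are polynomials in the $a_i$. So $\sigma$ is represented by
a polynomial in the $a_i$ and $\dot a_i$ that is linear in the $\dot a_i$. Both
$a_i$ and $\dot a_i$ have weight $i\geq1$. Since $\sigma$ is invariant, it is zero.
This contradicts Step 3. So $h=0$, and optimal surfaces are $(2,2)$-free.

\textbf{Step 5: All large bidegrees.}
Let $g$ be $(2,2)$-free of bidegree $(e,b)$, with $e$ and $b$ large. By
Proposition~\ref{prop-good} there is a $(2,1)$-free $g'$ of bidegree $(e,1)$. For
both surfaces, restriction to $s=0$ is a smooth map to the irreducible scheme
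$Z_e$. So after deforming them we may glue them along $s=0$. By
Remark~\ref{rmk-basic}(iv), $H^1(E\otimes\omega)=0$ on the union. A general
smoothing is $(2,2)$-free of bidegree $(e,b+1)$. By symmetry $(e+1,b)$ also
occurs, and the proposition follows by induction.
\end{proof}

\section{Proof of Theorem~\ref{thm-smooth}}\label{sec-proof}

In both cases $\nu>3d$, and there are $(2,2)$-free surfaces of all large
bidegrees. In case (i) this is Proposition~\ref{prop-22}. In case (ii) it is
Proposition~\ref{prop-count} with $r=a=2$, since $\nu\geq n>3d^2$.

\textbf{Integrality.}
Let $e$ be large. The stack $\mc{M}=\mc{M}_{0,2}(X,e)$ is the quotient by
$\Gm^2$ of the base point free locus in $Z_e$. So it is an integral local
complete intersection, and $\ev$ is smooth on its dense $2$-free locus. Hence
$\ev$ is dominant and its general fiber is reduced. By
Corollary~\ref{cor-pairs}, $W_2=Z_e\times_{\hX\times\hX}Z_e$ is irreducible. So the
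generic fiber of $Z_e\to\hX\times\hX$ is geometrically irreducible, and the same
follows for $\ev$. A general member is an embedding \cite[II.3.14]{K}, so the
general fiber is generically a variety.

\textbf{Separable rational connectedness.}
Write $e=e'+b$ with $e'$ and $b$ large and $p\nmid b$. Let $\mc{G}$ be a component
of the $(2,2)$-free locus in $Z_{e',b}$. For $g\in\mc{G}$ and $v\in\Gm$, put
$f_v(t)=g(t,vt)$. This is the restriction of $g$ to the curve $D_v=\{s=vt\}$, and
it is $2$-free. The map $v\mapsto f_v$ is a rational curve in one fiber of $\ev$.

Denote by $W$ the smooth scheme of pairs $(f,f')$ of $2$-free points of $Z_e$
with $f'(0)=\lambda f(0)$ and $f'(\infty)=\mu f(\infty)$ for some
$(\lambda,\mu)\in\Gm^2$. It is smooth over $\mc{M}\times_{X\times X}\mc{M}$, and
also over $\Gm^2$. Consider
$$
\Psi:\mc{G}\times\Gm^2\to W,\qquad(g,\lambda,v)\mapsto(f_1,\lambda f_v).
$$
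It covers the \'etale map $(\lambda,v)\mapsto(\lambda,\lambda v^b)$ of $\Gm^2$.
For $v\neq1$, the curves $D_1$ and $D_v$ meet transversally at the two marked
points. So the derivative of $\Psi$ on the fibers is the restriction map
$$
H^0(\PP^1\times\PP^1,E)\to H^0(D_1\cup D_v,E).
$$
This is surjective, because $H^1(E(-2,-2))=0$. Hence $\Psi$ is smooth where
$v\neq1$. Therefore $(g,v_1,v_2)\mapsto(f_{v_1},f_{v_2})$ is a generically smooth
map from $\mc{G}\times\Gm^2$ to $\mc{M}\times_{X\times X}\mc{M}$. Its restriction
over a general point of $X\times X$ shows that the general fiber of $\ev$ is
separably rationally connected. \qed

\section{Can the hypotheses be weakened?}\label{sec-misc}

\textbf{Small degrees.}
Let $X$ be the Fermat hypersurface of degree $d=q+1$, where $q$ is a power of
$p$. Then $E(-1)$ is the $q$-th Frobenius pullback of $\Omega_{\PP^n}(1)|_X$. So on
every rational curve of degree $e$ the bundle $E$ has a summand of degree at most
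$e-q$. There are no free curves of degree $e<q$. For these $e$ the conclusion of
Theorem~\ref{thm-smooth} fails, however large $n$ is.

\textbf{The boundary.}
Let $X$ be a Fermat hypersurface with $d\geq4$ and $p\nmid d$. It has a point $w$
lying on an $(n-3)$-dimensional family of lines, cf.~\cite{CS}. Join $w$ to $x$
and to $y$ by chains of two lines. Attach these chains, and $e-4$ lines through
$w$, to a contracted component. This gives a family of dimension at least
$(e-4)(n-2)-1$ in the fiber of $\Mbar_{0,2}(X,e)$. For large $e$ this exceeds the
dimension $e(n+1-d)-n$ of the fiber of $\mc{M}_{0,2}(X,e)$. So the whole Kontsevich
fiber is reducible.

\textbf{The bound on $n$.}
In characteristic $0$, if $6\leq 2d\leq n\leq d^2-2$ and $e$ is large, the canonical
class of $\Mbar_{0,0}(X,e)$ is big for general $X$ \cite{S2}, \cite[\S11]{S}. This
suggests that the bound in Theorem~\ref{thm-general} is optimal, but we do not
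prove it.

\textbf{Small characteristic.}
For $0<p\leq d$ and $d^2\leq n\leq3d^2$, the results above cover the general
hypersurface but not every smooth one. The method of Section~\ref{sec-cone} needs
free lines. The method of Section~\ref{sec-dim} cannot reach $d^2$ either. For even
$N<2d^2$, a smooth hypersurface containing a $\PP^{N/2-1}$ has $Z_{e,b}$ of excess
dimension for large $e$ and $b$. By Section~\ref{sec-proof} and
Corollary~\ref{cor-pairs}, when $\nu>3d$ the only missing ingredient is the
existence of $(2,2)$-free surfaces of all large bidegrees.

\end{document}
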